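\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{definition}[theo]{Definition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
We prove that a complete embedded self-shrinker of finite genus in $\R^3$ is properly embedded. It therefore has bounded curvature and finitely many ends, each conical or cylindrical. The same method shows that a complete embedded minimal surface of finite genus in $\R^3$ is proper, which is the embedded Calabi--Yau conjecture for finite genus. Both results come from a description of embedded planar domains at the scale of their curvature that needs neither properness nor an area bound.
\end{abstract}

\title[Finite genus and properness]{Complete embedded self-shrinkers and minimal surfaces of finite genus are proper}
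\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{}

A surface in $\R^3$ with unit normal $\nu$ and mean curvature $H=\operatorname{div}\nu$ is a self-shrinker if
\[
H=\frac{\langle x,\nu\rangle}{2}.
\]
These surfaces are the singularity models of the mean curvature flow. Song \cite{Song} showed that a properly embedded self-shrinker of finite genus satisfies $|A|\le C(1+|x|)$, provided $\int|A|^2$ is suitably bounded on small balls. He blew up at points of large curvature and excluded the small catenoid that appears. Wang \cite{Wang} later proved, without the integral bound, that each end is asymptotic to a regular cone or a round cylinder (see also \cite{SunWang}).

All these results assume properness, which is equivalent to quadratic area growth \cite{DingXin,ChengZhou}. H.-D. Cao asked whether completeness is enough (see \cite{ChengZhou,PigolaRimoldi}). For immersed surfaces it is not, even in genus zero: take the product of a line with a non-closed shrinking curve \cite{Halldorsson}. Properness is known to follow from finite Morse index \cite{ASZ}. We prove that it follows from embeddedness and finite genus. In this paper surfaces are connected and have no boundary, and \emph{embedded} means injectively immersed.

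\begin{theo}\label{shrinker}
Every complete embedded self-shrinker of finite genus in $\R^3$ is properly embedded.
\end{theo}

With \cite{Wang,SunWang} and Brendle's theorem \cite{Brendle}, this gives the following.

\begin{coro}
A complete embedded self-shrinker of finite genus in $\R^3$ has bounded curvature and finitely many ends, each asymptotic to a regular cone or a round cylinder. If its genus is zero, it is a plane, a round sphere or a round cylinder.
\end{coro}

The corresponding question for minimal surfaces is the embedded Calabi--Yau conjecture for finite genus of Meeks, P\'erez and Ros \cite[Conjecture 1.1]{MPRcy}. Colding and Minicozzi \cite{CMcy} proved it for finite topology. It is also known when the injectivity radius is positive \cite{MR}, when the curvature is locally bounded in $\R^3$ \cite{MPR04}, and when there are countably many ends \cite{MPRcy}. The case of uncountably many ends remained open. Our method settles it for surfaces without boundary; we do not treat the variant in \cite{MPRcy} that allows a compact boundary.

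\begin{theo}\label{minimal}
Every complete embedded minimal surface of finite genus in $\R^3$ is properly embedded.
\end{theo}

By \cite{MPRplanar}, the complete embedded minimal surfaces of genus zero are thus the plane, the catenoid, the helicoid and the Riemann examples. In higher dimensions, non-proper complete embedded minimal hypersurfaces of infinite topology exist \cite{AM}.

To treat both theorems together, we consider solutions of
\begin{equation}\label{eq}
H=\langle X,\nu\rangle,\qquad X(x)=ax+b\quad(a\in\R,\ b\in\R^3).
\end{equation}
This class is invariant under translations and dilations. Let $\B_s(x)$ be the intrinsic ball. Let $r(x)$ be the supremum of the $s$ such that $\B_s(x)$ is relatively compact and $|A|\le 1/s$ on it. Roughly, a point is \emph{$\delta$-good} if, at scale $r(x)$, the surface is $\delta$-close to a catenoid, a helicoid, a Riemann example, or a covering of a plane with one or two punctures (Definition \ref{standard}).

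\begin{theo}\label{local}
For every $\delta>0$ there is $N$ with the following property. Let $M$ be an embedded solution of \eqref{eq} and let $x\in M$ with $r(x)<\infty$. Suppose that $\B_{Nr(x)}(x)$ is relatively compact and planar, and that $r(x)|X|+r(x)^2|DX|\le 1/N$ on it. Then $x$ is $\delta$-good.
\end{theo}

The hypotheses are intrinsic. This matters because barrier arguments need the surface to be proper in an extrinsic ball, and that is what we do not know.

We prove Theorem \ref{local} by blowing up at a bad point near which all points of much smaller scale are good. Good points can be used in place of barriers. They let us follow two nearby sheets outwards from a tiny neck, and carry any third sheet lying between them back to the neck, where it cannot exist (Section \ref{follow}). Planarity then bounds the number of holes in a sheet, and the limit is flat (Section \ref{double}). If no pair of sheets collapses, the limit is properly embedded in a slab, a half-space or $\R^3$, and barriers become available (Section \ref{criterion}).

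The choice of blow-up point follows the strategy of \cite{CMcy}. The sublinear growth of the gap between two sheets goes back to \cite{CM2}, and the picture of sheets with at most two holes was obtained for proper planar domains in \cite{CM5}. The flux argument in Section \ref{criterion} is modelled on \cite{MPR04,MPRcy}. The published results we rely on are stated where they are used.

\section{Blow-up limits and standard surfaces}

Solutions of \eqref{eq} are critical for a weighted area, and stability refers to that functional. A \emph{planar} surface is an orientable surface of genus zero; any two closed curves on it have even intersection number. The function $r$ is $1$-Lipschitz for the intrinsic distance. The \emph{sheet} of $x$ is the piece of surface around $x$ that is a graph over the tangent disc of radius $r(x)/10$.

Let $M_n$ be embedded solutions with $X_n\to X$, and let $x_n\in M_n$ converge, with $r(x_n)$ bounded below. A subsequence has a pointed \emph{limit} $L$. This is an immersed solution which is either a plane or complete for the metric $r^{-2}g$. Each compact subdomain of $L$ is a smooth limit of diffeomorphic subdomains of $M_n$, and $r$ converges. The induced metric $g$ may be incomplete. We write $\partial L$ for its metric boundary, where $r$ tends to $0$. Each point of $L\cup\partial L$ has a \emph{position} in $\R^3$. The maximum principle and the Harnack inequality give:

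\begin{enumerate}
\item[(L1)] Two limits of the same sequence $M_n$ coincide near any common point.
\item[(L2)] If two disjoint graphs in $M_n$ converge to the same surface, their normalized difference subconverges to a positive Jacobi field.
\end{enumerate}

\begin{definition}\label{standard}
A \emph{model} is a catenoid, a helicoid or a Riemann minimal example. A \emph{flat standard surface} is one of the following:
\begin{itemize}
\item a plane minus one or two points;
\item the universal cover of a plane minus one point;
\item the Riemann surface of $\log\frac{\zeta-e_1}{\zeta-e_2}$, lying over a plane minus two points.
\end{itemize}
The missing points are its \emph{punctures}. A \emph{standard surface} is a model or a flat standard surface.

Let $K$ be standard and $o\in K$ with $r(o)=1$. Translate and dilate $M$ so that $x=0$ and $r(x)=1$. We say that $x$ is \emph{$\delta$-close} to $K$ if the ball of radius $1/\delta$ about $o$ in $(K,r^{-2}g)$ has an embedding $\varphi$ into $M$, with $\varphi(o)=x$, which is $\delta$-close in $C^2$ to the immersion of $K$ and satisfies $|r\circ\varphi-r|\le\delta$. The point $x$ is \emph{$\delta$-good} if it is $\delta$-close to some standard surface.
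\end{definition}

\begin{lemme}\label{closed}
A limit of standard surfaces, normalized by $r=1$ at the base point, is standard.
\end{lemme}

\begin{proof}
This is clear for flat surfaces, catenoids and helicoids. Up to scaling, a Riemann example has Gauss map $z$ and height differential
\[
dh=\frac{c\,dz}{\sqrt{z(z-\beta)(1-z/\alpha)}},\qquad |\alpha|=1/|\beta|\ge1,\quad c^2=\pm1
\]
(see \cite{MPRplanar}). Suppose first that $z$ stays in a compact subset of $\mathbb C^*$ at the base points. The limit is then a Riemann example if $\alpha$ stays bounded, and a catenoid or a helicoid if $\alpha\to\infty$.

Otherwise, by symmetry, we may assume $z\to\infty$. Put $\xi=\alpha\sqrt{1-z/\alpha}$. Then $z=(\alpha-\xi)(\alpha+\xi)/\alpha$ and $z\,dh=\pm2c\,(1+O(1/|z|))\,d\xi$. Where $z$ is large, the surface is therefore almost flat, and it covers the $\xi$-plane minus a neighborhood of $\pm\alpha$. A loop around both points encircles a planar end, so it closes up. A loop around one of them either closes up or induces a translation. Finally, $r$ is of order one near $\xi=\pm\alpha$. Hence the rescaled limit is a flat standard surface.
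\end{proof}

\begin{lemme}\label{isolated}
Suppose that $(M_n,x_n)$ converges to a model $K$. Let $w_n\in M_n$ be bounded in $\R^3$, and suppose that $(M_n,w_n)$ converges to a standard surface or a plane. Then, for large $n$, $w_n$ lies on the part of $M_n$ that converges to $K$.
\end{lemme}

\begin{proof}
By the strong half-space theorem \cite{HM}, two properly immersed minimal surfaces in $\R^3$ meet unless they are parallel planes. So (L1) forces the second limit to equal $K$. If the two approximating pieces were disjoint, (L2) would make $K$ stable. But a complete stable two-sided minimal surface in $\R^3$ is a plane \cite{FCS}.
\end{proof}

\section{Following two nearby sheets}\label{follow}

Put $\kappa=10^{-4}$. We choose the remaining constants in this order: a small $\eta_0$; a large $\Lambda$; a large $D$ and a small $\eta$; and finally a small $\delta$. The letter $C$ denotes constants that do not depend on $\delta$ or on the surface.

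Given $\rho>0$, call $x$ \emph{tame} if $\B_\rho(x)$ is relatively compact, $\rho|X|+\rho^2|DX|\le1$ on it, and each of its points with $r\le\rho$ is $\delta$-good. \emph{In this section all points are tame and all scales are at most $\delta\rho$.} We argue by compactness, using the following consequence of Lemma \ref{closed}:
\begin{equation}\label{T}
\begin{minipage}{0.85\textwidth}
if $\delta_n\to0$, $s_n\le\delta_n\rho_n$ and $r(x_n)/s_n$ is bounded below, then $(M_n-x_n)/s_n$ subconverges to a standard surface or a plane.
\end{minipage}
\end{equation}

\subsection{Chains}
A point $x$ with $r(x)\le\delta\rho$ is \emph{deep} if $r\le r(x)/D$ somewhere in $\B_{4r(x)}(x)$. As $D\to\infty$ and $\delta\to0$, rescalings at deep points converge to flat standard surfaces. So each deep point $x$ is $\varepsilon$-close to a flat standard surface $K(x)$, with $\varepsilon$ much smaller than $\Lambda^{-3}$. For fixed $D$ and $\delta\to0$, rescalings at points that are not deep converge to models.

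A \emph{rising step} is a geodesic $c:[0,\ell]\to M$ such that
\[
c(\ell)\text{ is deep},\qquad r(c(\ell))=\Lambda\, r(c(0)),\qquad r(c(t))\ge\tfrac12\big(r(c(0))+t\big).
\]
Every deep point $x$ is the start of a rising step, as long as the new scale is at most $\delta\rho$. Indeed, leave $x$ in a direction that points away from both punctures of $K(x)$. The end point is deep because its ball of radius $4r$ contains that of $x$. Every deep point $x$ is also the end of a rising step: go from $x$ towards the nearest puncture of $K(x)$ until $r$ has been divided by $\Lambda$. We call this step \emph{direct}.

A \emph{chain} is a sequence $x_0,\dots,x_J$, with a rising step from $x_{j+1}$ to $x_j$ for each $j$, such that $x_J$ is not deep. Every deep point begins a direct chain, since $r$ is positive on compact sets. We write $r_j=r(x_j)$.

Consider a direct chain, and let $z_j$ be the puncture of $K(x_j)$ nearest to $x_j$. The index $j$ is \emph{spiral} if $K(x_j)$ is an infinite cover with no other puncture within $r_j/10$ of $z_j$. Otherwise $j$ is \emph{closed}.

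If $j$ is closed, one of the circles of radius $r_j/2$ or $r_j/4$ about $z_j$ gives a closed curve $\mu_j\subset M$ that crosses the step from $x_j$ to $x_{j+1}$ exactly once. Earlier steps stay at distance at least $9r_j/10$ from $z_j$, and later steps stay within $10\,r_{j+1}$ of $z_j$.

If $j$ is spiral, then $K(x_j)$ shows that no circle about the puncture closes up at scale $r_{j+1}$. Hence all later indices are spiral. For $p$ near this part of the chain, we let $T^\pm p$ be the point on the normal line at $p$, on the side of $\pm\nu$, that is reached by going once around the puncture.

\subsection{Strips}
A \emph{strip} consists of two paths $p(t),q(t)$ in $M$ and a scale $\sigma(t)>0$ such that $r(p),r(q)\ge\sigma$, $|p-q|\le\eta_0\sigma$, and the sheets of $p$ and $q$ are disjoint at scale $\sigma$. Its length is $\int(|p'|+|\sigma'|)$. An \emph{intruder} at time $t$ is a point $w\in M$ lying strictly between these two sheets, with $|w-p|\le\sigma/100$ and $r(w)\ge\kappa\sigma$.

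\begin{lemme}\label{intruder}
An intruder at one end of a strip is joined to an intruder at the other end by a path in $M$ that stays between the two sheets. The length of this path is at most $C$ times the sum of $\sigma(0)$ and the length of the strip.
\end{lemme}

\begin{proof}
It suffices to treat a piece of strip of length at most $\sigma/100$. Normalize $\sigma=1$ and let $\eta_0,\delta\to0$. The two sheets converge to a single disc. By \eqref{T} and (L1), the limit of $M$ at $w$ covers this disc minus at most two points. So we can move $w$, avoiding these points, to a point within $1/200$ of the final position of $p$ and at distance at least $4\kappa$ from them. By embeddedness the path cannot cross either sheet.
\end{proof}

The path in Lemma \ref{intruder} preserves the sign of $\langle\nu(w),\nu(p)\rangle$.

For $s\le r(x)$, a \emph{rung} at $(x,s)$ is a pair $(p,q)$ with $p\in\B_{s/10}(x)$ and with $q\ne p$ on the normal line at $p$, such that $r(q)\ge\kappa s$. Its \emph{gap} is $|p-q|$. It is \emph{thin} if the gap is at most $\eta s$. We regard a thin rung as a strip of scale $\kappa s/100$.

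The pair $(x,s)$ is \emph{flat} if $x$ is deep or $s\le r(x)/D$. A \emph{level step} goes from a flat pair $(x,s)$ to a flat pair $(x',s')$ with $x'\in\B_{s/10}(x)$ and $s/2\le s'\le2s$. A rising step is regarded as going from $(c(0),r(c(0)))$ to $(c(\ell),r(c(\ell)))$.

\begin{lemme}\label{extend}
Given a step from $(x,s)$ to $(x',s')$, every thin rung at $(x,s)$ is joined to a rung at $(x',s')$ by a strip of length at most $Cs'$. The gap is multiplied by at most $C$ for a level step, and by at most $\Lambda^{1/2}$ for a rising step.

Moreover, two thin rungs at the same flat pair are joined by such strips to two rungs with the same first point.
\end{lemme}

\begin{proof}
Normalize $s=1$, and let $D\to\infty$ and $\eta,\delta\to0$. The limit of $M$ at $p$ is a plane $\Pi$ or a flat standard surface over $\Pi$. By \eqref{T} and (L1), the same holds for the limit at $q$. Let $E\subset\Pi$ be the set of the at most four punctures, and let $\zeta$ be a coordinate on $\Pi$ centered at $p$.

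Choose $p'$ within $s'/11$ of $x'$ and at distance at least $2\kappa s'$ from $E$. Go from $p$ to $p'$ along the straight segment, making a detour around the disc of radius $\kappa(1+|e|)/10$ about each puncture $e$ of the second limit. This path stays at distance at least $\kappa(1+|\zeta|)/20$ from $E$. Its length in each annulus $\{t<1+|\zeta|<2t\}$ is $O(t)$. Both sheets can be continued along it, which gives the strip. The last assertion is proved in the same way, with at most six punctures.

By (L2), the normalized gap converges to a positive harmonic function $v$ on the universal cover of $\Pi\setminus E$. We have $|\nabla\log v|\le2/\dist(\cdot,E)$, which gives the bound for a level step.

For a rising step, fix $m>1$. If every $e\in E$ satisfies $\big|\log|e/\zeta|\big|\ge m$, then $v$ is harmonic on a disc of radius $m$ in the coordinate $\log\zeta$. Hence $|\zeta|\,|\nabla\log v|\le2/m$. The remaining $\zeta$ lie in at most four annuli, each of width $2m$ in $\log|\zeta|$. Therefore
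\[
\log\frac{v(p')}{v(p)}\le C_0\Big(m+\frac{\log\Lambda}{m}\Big)
\]
with $C_0$ absolute. For $m=\sqrt{\log\Lambda}$ and $\Lambda$ large, this is less than $\frac12\log\Lambda$.
\end{proof}

\subsection{The end of a chain}

\begin{lemme}\label{shallow}
There is $\theta>0$ such that the following hold when $x$ is not deep.
\begin{enumerate}
\item A path of length at most $Cr(x)$, on which $r\ge r(x)/C$, joins $x$ to a deep point.
\item $|A|\ge\theta/r(x)$ somewhere in $\B_{r(x)/2}(x)$.
\item Every rung at $(x,r(x)/D)$ has gap at least $\theta\, r(x)$.
\end{enumerate}
\end{lemme}

\begin{proof}
Let $\delta\to0$; the rescaled limit is a model. Models contain deep points and have no flat open subset, which gives (1) and (2). Statement (3) follows from Lemma \ref{isolated}, since models are embedded.
\end{proof}

Start from a point $y$, pass to a nearby deep point by (1), and take rising steps in both directions. For any scale $s\ge Cr(y)$ we obtain a chain with
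\begin{equation}\label{climb}
s/\Lambda\le r_0\le s,\qquad J\ge\log_\Lambda\frac{s}{r(y)}-C,\qquad d(x_j,y)\le C\max\{r_j,r(y)\}.
\end{equation}
The path from $y$ to $x_0$ has $r\ge r(y)/C$.

\begin{prop}\label{partner}
There is $J_0$ such that the following hold for every chain and every $j\le J-J_0$. Put $h=\eta\, r_j\,\Lambda^{-(J-J_0-j)/2}$.
\begin{enumerate}
\item There is a rung $(p,q)$ at $(x_j,r_j)$ with gap at most $h$ and no intruder, such that $d(p,q)\le Cr_j$. The side of the chain on which $q$ lies does not depend on $j$.
\item Suppose the chain is direct and $j-1$ is spiral. For each sign there is a rung $(p,T^\pm p)$ at $(x_j,r_j)$ with gap at most $h$. Each of its intruders $w$ satisfies $\langle\nu(w),\nu(p)\rangle<0$ and $d(p,w)\le Cr_j$.
\end{enumerate}
\end{prop}

\begin{proof}
We first find such rungs, with gap at most $\eta r_i$, at some index $i\ge J-J_0$. Suppose this fails along a sequence with $J_0\to\infty$ and $\delta\to0$. Rescaled at $x_J$, the surfaces converge to a model $K$. For each $k$, the points $x_{J-k}$ converge to a point of $K$ where $r=\Lambda^k$.

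On a fixed model, a point $p$ with $r(p)$ large lies on an almost horizontal sheet. On at least one side, its normal line meets the model again at distance $o(r(p))$. The first such point $q$ has $r(q)\sim r(p)$ and $d(p,q)\le4r(p)$. By Lemma \ref{isolated}, an intruder would lie on $K$, so there is none. This gives (1) at the index $J-k$, for $k$ large.

In case (2) the model is a helicoid, because large circles close up on the other models. On a helicoid exactly one sheet lies between $p$ and $T^\pm p$. It has the opposite normal and is within distance $4r(p)$ of $p$. Lemma \ref{isolated} then gives (2) at the index $J-k$. This is a contradiction.

Now extend these rungs from $x_i$ to $x_j$ by Lemma \ref{extend}. Each step divides the ratio of gap to scale by at least $\Lambda^{1/2}$, and the whole strip has length at most $Cr_j$. In case (2), the second path is $T^\pm$ of the first. By Lemma \ref{intruder}, an intruder at $x_j$ can be carried back to $x_i$.
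\end{proof}

\section{Double limits}\label{double}

A sequence $(M_n,x_n)$ with $X_n\to X$ is \emph{tame} if for every $R$ there is $\rho>0$ such that, for large $n$, the ball $\B_R(x_n)$ is planar and consists of tame points. Let $L$ be the limit of such a sequence. It is planar. Each construction below stays within bounded distance of the base points, so Section \ref{follow} applies at small scales. We pass to subsequences freely.

A \emph{funnel} in $L$ is a limit of chains in $M_n$ with $J\to\infty$. It converges to a point of $\partial L$.

We say that $L$ is \emph{doubled} if some disc in $L$ is also the limit of discs in $M_n$ that are disjoint from those converging to $L$ there, and whose centers form a tame sequence. The limit at these centers is then doubled as well. By Proposition \ref{partner}(1), a limit with a funnel is doubled.

\begin{prop}\label{flat}
If $L$ is doubled, then an open subset of $L$ lies in a complete stable two-sided immersed solution of \eqref{eq}. If moreover $X=0$, then $L$ is a plane or a flat standard surface.
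\end{prop}

\begin{proof}
The doubling provides rungs whose gap tends to $0$. By Lemma \ref{extend} and finitely many level steps of small scale, we can extend them along any path in $L$. The resulting strip stays as close to the path as we wish, and its gap still tends to $0$.

By Lemma \ref{shallow}(3), each point of $L$ with $r$ small is therefore a limit of deep points. So the direct chains starting near such a point converge to a funnel. By a diagonal argument we obtain a family of direct funnels starting at a dense set of such points. Their end points are dense in $\partial L$. From now on, ``funnel'' means a member of this family.

A funnel is \emph{closed} if all its indices are closed, and \emph{spiral} otherwise. Proposition \ref{partner}(1) attaches to each closed funnel a \emph{side} of $L$.

\begin{lemme}\label{topology}
Let $a$ be a closed funnel and $b$ another funnel, ending at positions $z_a$ and $z_b$. Then $b$ is closed. If $z_a\ne z_b$, the sides of $a$ and $b$ are opposite.
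\end{lemme}

\begin{proof}[Proof of the lemma]
Suppose that $b$ is spiral, or that $b$ is closed, has the same side as $a$, and $z_b\ne z_a$. Take a path $\alpha$ in $L$ which comes out of $a$, goes into $b$, and avoids the position $z_a$ in between. For $j$ large, the closed curve $\mu=\mu_j$ of $a$ is crossed exactly once by $\alpha$.

Fix $k\gg j$. At the $k$-th point of $a$, take the rung of Proposition \ref{partner}(1). Extend it along $\alpha$ to the $k$-th point of $b$. We get a strip $(p(t),q(t))$, which has no intruder by Lemma \ref{intruder}. At $b$, Proposition \ref{partner} gives a second rung on the same side; we use part (2) if $b$ is spiral. By Lemma \ref{extend}, we may write the two rungs as $(p,q)$ and $(p,q')$.

Since $q'$ is not an intruder for $(p,q)$, either $q=q'$ or $q$ is an intruder for $(p,q')$. In both cases, Proposition \ref{partner} joins $q$ to $p$ by a path whose length is at most $C$ times the scale of $b$ at level $k$. A similar short path joins the two points at the other end of the strip. These two paths and the two sides of the strip form a closed curve $\lambda$ in $M_n$.

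The two short paths miss $\mu$, because $k\gg j$. The sides of the strip are close to $\alpha$, so they can meet $\mu$ only along $a$, or along $b$ if $z_b=z_a$. Along $a$, the path $p(t)$ crosses $\mu$ an odd number of times, and $q(t)$ is on a different sheet.

If $z_b=z_a$, then $b$ is spiral. Along $b$, the point $q(t)$ lies between the sheet of $p(t)$ and the next turn of the spiral, possibly on the latter, since the strip has no intruder. A curve in $M_n$ that starts between two consecutive turns, or on one of them, and goes once around $z_b$ cannot close up. So $\mu$ meets neither path along $b$.

Thus $\lambda$ and $\mu$ have odd intersection number, contradicting planarity.
\end{proof}

\emph{Case 1: $\partial L=\varnothing$, or some funnel is closed.} By Lemma \ref{topology}, all funnels are closed, and $\partial L$ has at most two positions.

Let $y\in L$ be close to a boundary point with position $z$. Each point near $y$ with $r\ll r(y)$ is close to the end of a funnel, hence to $z$. So the punctures of $K(y)$ within $10r(y)$ of $y$ are all very close to $z$. Since funnels are closed, $y$ lies on an almost flat annulus around $z$. These annuli fit together into a punctured disc whose area ratios are close to $1$. By Allard's theorem the puncture is removable. Thus $\ell=L\cup\partial L$ is a smooth complete surface, and $\partial L$ is discrete in it.

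\emph{Case 2: $\partial L\ne\varnothing$ and all funnels are spiral.} Consider two disjoint sheets of $M_n$ with the same limit and the same normal. Call them \emph{consecutive} if, for large $n$, they have no intruder with that normal. By Lemma \ref{intruder}, this property persists along strips. A given sheet is consecutive to at most one sheet on each side.

By Proposition \ref{partner}(2), the sheets of $p$ and $T^\pm p$ are consecutive along each funnel, and their gap tends to $0$. Near a funnel, $T=T^+$ is therefore a local isometry of $L$ that preserves positions and normals.

We claim that $T$ can be continued along every path $p(t)$ in $L$. Otherwise $Tp(t)$ tends to $\partial L$ while $p(t)$ does not. Then a funnel starts near $Tp(t)$ and is so short that it lies over the sheet of $p(t)$. That sheet is consecutive to the funnel on the negative side, so it contains the image of the funnel under $T^-$. This is absurd, since $r$ tends to $0$ along that image.

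The same argument applies to $T^-$. By the uniqueness of consecutive sheets, $T$ is single-valued and agrees with $T^+$ along every funnel. No power of $T$ has a fixed point, because $T$ moves sheets monotonically in $M_n$. So $L\to L/T$ is an infinite cyclic covering of oriented surfaces. As in Case 1, each funnel gives a removable puncture of $L/T$. The monodromy around it is $\pm1$.

Two punctures cannot have the same sign. If they did, a figure-eight loop around them in a twice-punctured disc would lift to a closed curve $\lambda\subset L$. The curves $\lambda$ and $T\lambda$ would cross exactly once, whereas $L$ is planar. Hence there are at most two punctures, with opposite signs. Filling them in gives a smooth complete surface $\ell$.

\emph{Stability.} In Case 2, the gap between $p$ and $Tp$ gives a positive Jacobi field on $L$ by (L2). So $L$ is stable. Lift a test function from $L/T$ and cut it off slowly along the orbits of $T\cong\mathbb Z$; this shows that $L/T$ is stable. Points have zero capacity, so $\ell$ and its universal cover are stable.

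In Case 1, let $L'$ be the second limit given by the doubling, and let $\ell'$ be the associated complete surface. The surfaces $\ell$ and $\ell'$ share an open set, so they have the same universal cover $\tilde\ell$. If $L'$ is in Case 2, then $\tilde\ell$ is stable. If $L'$ is in Case 1, then $M_n$ contains two disjoint graphs over each compact subdomain of $\tilde\ell$ minus a discrete set. Again (L2) shows that $\tilde\ell$ is stable.

Finally, if $X=0$, then $\ell$ is a plane \cite{FCS}. In Case 1, $L$ is this plane minus at most two points. In Case 2, $L$ is one of the two infinite covers of Definition \ref{standard}.
\end{proof}

\section{A criterion for properness}\label{criterion}

Let $L$ be an embedded minimal surface, not necessarily complete. We consider the following property.

\begin{enumerate}
\item[(P)] Whenever points of $L$ leave every compact subset of $L$ and converge to some $z\in\R^3$, there are a plane through $z$ and at most two exceptional points in it, such that every closed disc in the plane avoiding these points is a smooth limit of graphs contained in $L$.
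\end{enumerate}

\begin{prop}\label{proper}
A non-flat embedded minimal surface of finite genus that satisfies \emph{(P)} is properly embedded.
\end{prop}

We use the following published results.

\begin{enumerate}
\item[(a)] \cite[Theorem 1.4]{MPRstructure}. Let $S\subset\R^3$ be closed and countable. A non-flat leaf of a minimal lamination of $\R^3\setminus S$ whose closure contains a plane has infinite genus.

\item[(b)] \cite[Corollary 0.8]{CMcy}. There is $\epsilon>0$ such that, if $\B_{2R}(x)$ lies in the interior of an embedded minimal disc in $\{x_3>0\}$ and $|x|<\epsilon R$, then $|A|\le1/R$ on $\B_R(x)$.

\item[(c)] The local picture on the scale of topology (\cite{MPRpicture}, in the form used in \cite[Section 3]{MPRcy}). Suppose that balls $\B_c(y_k)$ in an embedded minimal surface $L$ are relatively compact and planar, and that the injectivity radius at $y_k$ tends to $0$. Then there are points $p_k$ with $d(p_k,y_k)\to0$, and numbers $\iota_k\to0$ and $R_k\to\infty$, with the following properties. The component $C_k$ of $L\cap B(p_k,R_k\iota_k)$ through $p_k$ has compact closure. A subsequence of $(C_k-p_k)/\iota_k$ converges either smoothly, with multiplicity one, to a catenoid or a Riemann example, or to a parking garage with two oppositely handed columns.

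\item[(d)] \cite{MPRremovable}. A minimal lamination of a punctured ball with $|A|\le C/|x|$ extends across the puncture. A stable minimal surface in $\R^3\setminus\{0\}$ that is complete away from $0$ has a plane as its closure.

\item[(e)] \cite{CKMR}. A minimal surface with nonempty boundary that is properly immersed in $\R^3$ and lies in a half-space is parabolic: bounded harmonic functions on it are determined by their boundary values.
\end{enumerate}

In each of the three pictures in (c), the surface away from the center consists of stacked annular layers. The layers above a given gap are separated from those below it by a closed curve of length $O(\iota_k)$. This curve is a horizontal circle, or a connection loop passing through the two columns. We call it a \emph{neck}.

\begin{proof}[Proof of Proposition \ref{proper}]
Suppose that $L$ is not proper. The planes given by (P) cross neither $L$ nor each other. So they are disjoint from $L$, and there are one or two of them. They bound an open half-space or slab $W$ in which $L$ is properly embedded. In particular $L$ separates $W$. Let $F\subset\partial W$ be the finite set of exceptional points.

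Consider a path that lies in $L$, or in the closure of a component of $W\setminus L$, and that converges to a point of $\partial W$. Such a path cannot cross the graphs in (P). Therefore:
\begin{equation}\label{F}
\text{every such path converges to a point of $F$.}
\end{equation}

Let $S\subset\partial W$ be the set of limits of sequences in $L$ along which $r\to0$. The closure of $L$ is a minimal lamination of $\R^3\setminus S$. By (a), $S$ is not finite. Pick $z\in S\setminus F$ and $y_k\to z$ with $r(y_k)\to0$. We may assume that $z\in P=\{x_3=0\}$ and $W\subset\{x_3>0\}$.

By \eqref{F}, balls of a fixed radius about the $y_k$ are relatively compact in $L$. They are planar for large $k$, because the genus is finite. By (b), the injectivity radius at $y_k$ tends to $0$. So (c) applies.

None of the three pictures lies in a half-space. After decreasing $R_k$, we may thus assume that $\overline{B}(p_k,R_k\iota_k)\subset W$. For any fixed $R$ and for large $k$,
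\begin{equation}\label{only}
L\cap B(p_k,R\iota_k)\subset C_k.
\end{equation}
Otherwise, a least-area surface separating $C_k$ from another component of $L\cap B(p_k,R_k\iota_k)$ would pass through $B(p_k,R\iota_k)$. After rescaling it would converge to a plane. But every plane crosses a catenoid or a Riemann example, and an almost flat disc cannot avoid the spirals of a column.

\emph{A barrier.} Let $\gamma$ be a neck in $C_k$. For large $k$ it separates $L$, and neither side of it lies in its convex hull. Exhaust $W$ by convex domains. In the closure of each of the two components of $W\setminus L$, minimize area among surfaces homologous to one side of $\gamma$ and with the same boundary. In the limit we get two stable surfaces with boundary $\gamma$, properly embedded in $W$.

Their components through $\gamma$ cannot both be compact. If they were, their union would enclose a side of $\gamma$ within the convex hull of $\gamma$. Let $\Sigma$ be a non-compact one.

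By \eqref{F}, $\Sigma$ is complete away from $\gamma\cup F$. Schoen's estimate \cite{Schoen} gives $|A|\le C/\dist(\cdot,\gamma\cup F)$. By (d), the closure of $\Sigma$ extends across $F$ as a lamination. The leaf through a point of $F$ lies in $\partial W$, by the maximum principle. So $\Sigma$ is complete away from $\gamma$, and $|A|\le C/\dist(\cdot,\gamma)$.

By the second part of (d), at every scale $s\gg\iota_k$ the surface $\Sigma$ is locally close to a plane in the shell $\{s<|x-p_k|<2s\}$. For the part of $\Sigma$ attached to $\gamma$, this plane passes close to $p_k$. Fix $R$ large and put $B=B(p_k,R\iota_k)$. Near $\partial B$, that part of $\Sigma$ is an embedded multi-valued graph, and it closes up because $\Sigma$ is proper in $W$.

Continuing outwards through all scales, we get an annulus $\mathcal A\subset W$ with boundary on $\partial B$. It is properly embedded in $\R^3$ and is an almost flat graph in each shell. If $\mathcal A$ lies in $L$, we push it off $L$ slightly. So $\mathcal A\cap L=\varnothing$.

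The set $\mathcal A\cup\overline B$ divides $\R^3$ into a lower component, which contains $P$, and an upper component. By \eqref{only} and (c), there is a neck $\gamma'$, possibly empty, that meets every path in $L$ from the upper component to the lower one.

\emph{The flux.} Fix a compact arc $\sigma\subset L$ in a regular level set $\{x_3=t\}$, not passing over $z$. As $k\to\infty$, the annuli $\mathcal A$ converge to $P$ away from $z$. So for large $k$ the arc $\sigma$ lies in the upper component, and $\gamma'$ lies below height $t$.

Let $L^+$ be the component of $L\setminus\gamma'$ that contains $\sigma$. It does not meet the lower component. Hence $L^+\cap\{x_3\le t\}$, together with its boundary, is properly embedded in $\R^3$. By (e), the bounded harmonic function $t-x_3$ on it is the increasing limit of harmonic functions $u_i\ge0$ on a compact exhaustion, which have the same values on $\gamma'$ and vanish on the rest of the boundary.

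The flux of $u_i$ through $\sigma$ is at most its flux through $\gamma'$. In the limit,
\[
\int_\sigma|\nabla x_3|\le2\operatorname{length}(\gamma')=O(\iota_k).
\]
The left-hand side is positive and independent of $k$, a contradiction.
\end{proof}

\section{Proofs of the main theorems}

We first record how (P) is obtained.

\begin{lemme}\label{planes}
Let $X_n\to0$. Let $y_n\in M_n$ converge to $z$, and suppose that $(M_n,y_n)$ is tame with $\rho$ independent of $R$. Assume that one of the following holds:
\begin{enumerate}
\item $r(y_n)\to0$;
\item there is a second such sequence $y_n'\to z$, the values $r(y_n)$ and $r(y_n')$ are bounded below, and the sheets of $y_n$ and $y_n'$ are disjoint.
\end{enumerate}
Then there are points $x_n$, at bounded intrinsic distance from $y_n$, such that a subsequence of $(M_n,x_n)$ converges to a plane through $z$ or to a flat standard surface over such a plane.
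\end{lemme}

\begin{proof}
In case (1), apply \eqref{climb} with $s=\delta\rho$, and let $x_n$ be the first point of the chain. The limit has a funnel ending at $z$. In case (2), take $x_n=y_n$; the limit is doubled by (L1). In both cases Proposition \ref{flat} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We may assume that $\delta$ is as small as Section \ref{follow} requires. Suppose that $x_n\in M_n$ satisfies the hypotheses with $N=n$ but is not $\delta$-good.

If a bad point with $r\le r(x_n)/2$ lies within distance $nr(x_n)/4$ of $x_n$, move to it, and repeat with the new point in place of $x_n$. The total distance travelled is at most $nr(x_n)/2$. The process stops, because $r$ is bounded below on the original ball. Translate the last point to the origin, and rescale so that $r=1$ there.

We obtain a sequence of bad points $0\in M_n$ such that every point of $\B_{n/4}(0)$ with $r\le1/2$ is $\delta$-good. This sequence is tame with $\rho=1/2$, and $X_n\to0$. Let $L$ be its limit. It suffices to show that $L$ is standard, for then $0$ is $\delta$-good for large $n$. Note that $L$ is not a plane, since $r(0)=1$.

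If $L$ is doubled, it is standard by Proposition \ref{flat}. Suppose that it is not doubled. Then $L$ is embedded, since two points with the same position would double it. It is also non-flat. Indeed, a flat $L$ would have nonempty boundary, and by Lemma \ref{shallow}(2) it would have a funnel.

Let $y_k\in L$ leave every compact set and converge in $\R^3$. Along a subsequence, either $r(y_k)\to0$, or $r(y_k)$ is bounded below and small sheets about the $y_k$ are pairwise disjoint. Approximate $y_k$ in $M_{n(k)}$, with $n(k)$ growing fast enough, and apply Lemma \ref{planes}. In the first case the path in \eqref{climb} has $r\ge r(y_k)/C$. So in both cases the graphs we obtain can be taken in $L$ itself. Hence $L$ satisfies (P).

By Proposition \ref{proper}, $L$ is properly embedded. Meeks, P\'erez and Ros \cite{MPRplanar} proved that a non-flat properly embedded minimal planar domain in $\R^3$ is a catenoid, a helicoid or a Riemann example. So $L$ is a model.
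\end{proof}

\begin{proof}[Proof of Theorem \ref{minimal}]
Let $M$ be complete, embedded, non-flat and of finite genus. It is planar outside a compact set, and $r$ is bounded below near that set. By Theorem \ref{local}, there is $\rho>0$ such that every point with $r\le\rho$ is $\delta$-good.

Since $M$ is complete, $(M,y_k)$ is tame for every sequence $y_k$ that leaves all compact subsets of $M$. Lemma \ref{planes} then gives (P), and Proposition \ref{proper} shows that $M$ is proper.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shrinker}]
Let $M$ be a complete embedded self-shrinker of finite genus. We use the following theorem of Alencar, Silva Neto and Zhou \cite{ASZ}: there is no complete stable two-sided immersed self-shrinker in $\R^3$, whether proper or not.

By Theorem \ref{local}, for every $R$ there is $\rho>0$ such that each point of $M\cap B(0,R)$ with $r\le\rho$ is $\delta$-good. Suppose that $M$ is not proper. Then some sequence $y_k$ leaves every compact subset of $M$ and converges in $\R^3$. The sequence $(M,y_k)$ is tame, with $X=x/2$.

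If $r(y_k)\to0$ along a subsequence, then \eqref{climb} gives a limit with a funnel. Otherwise we may assume that small sheets about the $y_k$ are pairwise disjoint. In both cases we obtain a doubled limit. Proposition \ref{flat} then produces a complete stable two-sided self-shrinker, a contradiction.
\end{proof}

\end{document}
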